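\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PPP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Adele}{\mathbf{A}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Wc}{\widehat{W}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\meas}{meas}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
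\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\title{\sffamily\bfseries On the leading constant for random smooth Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that almost all locally soluble members of a family of smooth Fano varieties over $\Q$ have, asymptotically, at least twice as many rational points as the Manin--Peyre formula predicts. The factor $2$ is the order of the transcendental Brauer group. The heights range from the expected size of the first point up to a power of that size, and the power can be made arbitrarily large by increasing the dimension.
\end{abstract}

\section{Introduction}
Manin's conjecture \cite{FMT} predicts the number of rational points of bounded height on a smooth Fano variety. The leading constant was proposed by Peyre \cite{Peyre} and amended by Batyrev and Tschinkel \cite{BT98}. With the exceptional thin set of \cite{Peyre03}, the prediction is as follows.

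\begin{conjecture}\label{conj}
Let $X$ be a smooth Fano variety over $\Q$ whose rational points are not thin, and let $H$ be an anticanonical height. For a suitable thin set $\Omega$ one has
\[
\#\{x\in X(\Q)\setminus\Omega: H(x)\le B\}\sim c(X)B(\log B)^{\rk\Pic X-1},
\]
where $c(X)=\alpha(X)\cdot\#\HH^1(\Q,\Pic X_{\overline\Q})\cdot\tau(X(\Adele)^{\Br})$. Here $\alpha(X)$ is the cone constant and $\tau$ is the Tamagawa measure.
\end{conjecture}

The middle factor is the order of the algebraic Brauer group modulo constants. Chan, Koymans, Rome and Santens \cite{CKRS} found terminal Fano varieties for which the analogous constant is too small, and asked whether one should use the full Brauer group, as Loughran and Santens \cite{LS} do in Malle's conjecture. Their examples are rational, and the Brauer classes exist only on the smooth locus. This leaves open the possibility that the phenomenon is caused by singularities and is absent from the original setting of Conjecture~\ref{conj}. In this paper we detect it on smooth Fano varieties of Picard rank one.

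Let $n$ be a large integer and put
\[
k=2n-1,\qquad N=n(n+1)/2 .
\]
Identify $\AAA^N$ with the space of symmetric $n\times n$ matrices, and write $a\cdot x=\sum_{i\le j}a_{ij}x_{ij}$. Let $W$ be the double cover of the locus $\{\rk x\le 4\}\subset\PPP^{N-1}$ which chooses a ruling of a quadric of rank $4$. For $\ba=(a_1,\dots,a_k)\in\AAA^{kN}$ consider
\[
X_\ba:\quad a_1\cdot x=\dots=a_k\cdot x=0\quad\text{in } W .
\]
Ottem and Rennemo \cite{OR} proved that for $\ba$ in a dense open set $\mathcal U$, this is a smooth Fano variety of dimension $2n-6$ with geometric Brauer group $\Z/2\Z$. Its geometric Picard group is generated by $-K_{X_\ba}=\mathcal O(1)$, so that $c(X_\ba)=\tau(X_\ba(\Adele)^{\Br})$. We use the usual height $H$ of $\PPP^{N-1}$, and write $\mathcal X\subset\AAA^{kN}\times W$ for the total space of the family.

Let $\mathcal F(A)$ be the set of $\ba\in\Z^{kN}\cap\mathcal U(\Q)$ with entries in $[-A,A]$ and $X_\ba(\Adele)\ne\varnothing$. We show in Proposition~\ref{prop:size} that $\#\mathcal F(A)\gg A^{kN}$ and that $c(X_\ba)$ typically has order $A^{-k}$. A property holds for \emph{almost all} $\ba\in\mathcal F(A)$ if it has $o(A^{kN})$ exceptions as $A\to\infty$. Given $\theta>1$, we consider functions $B=B(A)$ with
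\begin{equation}\label{eq:range}
B/A^k\to\infty\qquad\text{and}\qquad B\le A^{\theta k}.
\end{equation}
The first condition says that the predicted number of points tends to infinity. At the other end of the range the prediction is about $B^{1-1/\theta}$.

\begin{theorem}\label{thm:main}
For every $\theta>1$ there is an $n_0$ such that the following holds for $n\ge n_0$. Let $B$ satisfy \eqref{eq:range}, let $\Omega\subset\mathcal X(\Q)$ be thin and let $\epsilon>0$. Then almost all $\ba\in\mathcal F(A)$ satisfy
\[
\#\{x\in X_\ba(\Q)\setminus\Omega: H(x)\le B\}\ge(2-\epsilon)\,c(X_\ba)B .
\]
\end{theorem}

The factor is exactly $2$ once we discard a negligible set of points of $W$, the same for every $\ba$. The remaining points equidistribute in the Brauer--Manin set.

\begin{theorem}\label{thm:equi}
Let $\theta,n,B$ be as in Theorem~\ref{thm:main}. There are sets $\mathcal E_A$, containing a proportion $o(1)$ of the points of $W(\Q)$ of height at most $B$, with the following property. For every continuous $f\colon W(\Adele)\to\R$ and every $\epsilon>0$, almost all $\ba\in\mathcal F(A)$ satisfy
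\[
\Bigg|\sum_{\substack{x\in X_\ba(\Q)\setminus\mathcal E_A\\ H(x)\le B}}f(x)-\#\Big(\frac{\Br X_\ba}{\Br\Q}\Big)\,B\int_{X_\ba(\Adele)^{\Br}}f\,\mathrm d\tau\Bigg|\le\epsilon\, c(X_\ba)B .
\]
\end{theorem}

\begin{corollary}\label{cor:hasse}
For all large $n$, the Hasse principle holds for $100\%$ of the varieties $X_\ba$. More precisely, if $\xi(A)\to\infty$, then for almost all $\ba\in\mathcal F(A)$ there is a point of $X_\ba(\Q)$ of height at most $\xi(A)A^k$.
\end{corollary}

\begin{remark}
These results fall short of disproving Conjecture~\ref{conj}, in which $X$ is fixed and $B\to\infty$. They show that its formula is wrong for almost every $X_\ba$ at any prescribed height in the range \eqref{eq:range}. We also do not bound the number of points of $\mathcal E_A$ on $X_\ba$; such points can only increase the discrepancy.
\end{remark}

\subsection{Counting on random varieties}
Our strategy is the variance method of Br\"udern and Dietmann \cite{BD} and of Browning, Le Boudec and Sawin \cite{BLS}. From the latter paper, which proves the Hasse principle for almost all Fano hypersurfaces other than cubic surfaces, we take the idea of a localised counting function. See also Le Boudec \cite{LB} and Matsuzawa and Suzuki \cite{MS} for Manin's conjecture on average over hypersurfaces, and Poonen and Voloch \cite{PV} for local solubility in families. There is no transcendental Brauer group in these families. Our main term comes from a count of symmetric matrices of given rank, a problem studied by Eskin and Katznelson \cite{EK}. The factor $2$ enters as the Tamagawa number of $\SO_4$, as it does for homogeneous spaces in the work of Borovoi and Rudnick \cite{BR}.

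The main difficulty is the variance. The variety $X_\ba$ is a quotient of a system of $2n-1$ quadrics in $4n$ variables, which is about half the number of variables that square-root cancellation would require. The coefficients are smaller than $B^{1/k}$, so we cannot rely on the lattice of linear forms vanishing at two points having a short basis. Worse, if two points lie on one random hyperplane $K$ times more often than independence suggests, then they lie on $X_\ba$ about $K^{2n-1}$ times too often. We therefore need large deviation bounds for $K$ with exponent larger than $2n$, at every scale up to $K\approx B$. These are proved in Section~\ref{s:variance}.

\begin{question}
Can one show, for a single smooth Fano variety over $\Q$, that the transcendental Brauer group contributes to the leading constant as $B\to\infty$?
\end{question}

\subsection*{Layout of the paper}
Section~\ref{s:construction} describes the varieties and their Tamagawa measures. In Section~\ref{s:quaternary} we count points on $W$, and in Section~\ref{s:local} we control the local densities of $X_\ba$. Section~\ref{s:variance} contains the main new argument. The theorems are deduced in Section~\ref{s:end}.

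We write $|\cdot|$ for the maximum norm, $\TT=\R/\Z$, $e(t)=e^{2\pi it}$, and $\|\cdot\|$ for the distance to the nearest integer vector in the maximum norm. The letter $p$ denotes a prime, or $\infty$ where indicated. Implied constants may depend on $n$ and $\theta$. We always assume that $n$ is large in terms of $\theta$.

\section{Construction of the varieties}\label{s:construction}
\subsection{The variety $W$ and its sections}
Let $\Wc$ be the variety of pairs $\bx=(x,o)$, where $x$ is a symmetric matrix of rank at most $4$ and $o=(o_I)$ is indexed by the $4$-subsets of $\{1,\dots,n\}$, with $\det x_{I,J}=o_Io_J$ for all $I,J$. It is the quotient by $\SO_4$ of the space of $4\times n$ matrices, through $v\mapsto(v^Tv,\wedge^4v)$. The group $\mathbb G_m$ acts by $t\bx=(tx,t^2o)$, and $W=(\Wc\setminus\{0\})/\mathbb G_m$. Over the locus $\rk x\ge3$ the quotient map is an $\SO_4$-torsor, and $\Wc$ is smooth of dimension $4n-6$ there \cite[\S2.2]{OR}.

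Write $\Wc_4$ for the locus $\rk x=4$, and $M^*$ for the variety of $4\times n$ matrices of rank $4$. If $g$ is a symmetric $4\times 4$ matrix with $\det g=d^2\ne0$, we have an $\SO(g)$-torsor
\[
\pi_{g,d}\colon M^*\to\Wc_4,\qquad v\mapsto(v^Tgv,\ d\wedge^4v).
\]
A point of $\Wc_4$ over a field determines a quaternary quadratic form of square determinant. It lifts along $\pi_{g,d}$ exactly when this form is equivalent to $g$.

The conic parametrising the chosen ruling defines a Brauer class $\mathcal A$ on the locus $\rk x\ge3$ of $W$. It is also the conic given by any non-degenerate ternary subform of $x$. For $p\le\infty$ let $\chi_p=\pm1$ be its local invariant, written multiplicatively. On $\Wc_4(\Q_p)$ we have $\chi_p=1$ exactly when the quaternary form is isotropic. If $p$ is odd and $x$ is integral of rank at least $3$ modulo $p$, then $\chi_p=1$.

Let $\Sigma(\ba)$ be the set of geometric points of $X_\ba$ at which either $\rk x\le2$, or the differentials of the functions $a_j\cdot x$ on $\Wc$ are dependent. Let $\mathcal U$ be the open set where $\Sigma(\ba)$ is empty. The rank $2$ locus has dimension $k-1$, so $\mathcal U$ is non-empty by Bertini's theorem.

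\begin{theorem}[{Ottem--Rennemo \cite[Theorem 1.1 and \S\S1--3]{OR}}]\label{thm:OR}
For $n\ge5$ and $\ba\in\mathcal U(\mathbb C)$, the variety $X_\ba$ is smooth and Fano of dimension $2n-6$. Its Picard group is generated by $\mathcal O(1)=-K_{X_\ba}$, and its Brauer group has order $2$ and is generated by $\mathcal A$.
\end{theorem}

The reference treats general $\ba$; the statement extends to all of $\mathcal U$ because the family is smooth and proper there. For $\ba\in\mathcal U(\Q)$, the Hochschild--Serre spectral sequence now shows that $\Br X_\ba/\Br\Q$ has order $2$ and is generated by $\mathcal A$. Thus $X_\ba(\Adele)^{\Br}$ is the set on which $\chi\coloneqq\prod_{p\le\infty}\chi_p$ equals $1$.

\subsection{Tamagawa measures}
Let $\omega$ be the volume form on the locus $\rk x\ge3$ of $\Wc$ obtained by dividing $\mathrm dv$ by an invariant form on $\SO_4$. It is homogeneous of degree $2n$. Where the leading $4\times4$ block $g$ of $x$ is invertible, write $x=(1\ u)^Tg\,(1\ u)$ and $d=o_{\{1,2,3,4\}}$. Put $v=(v_0\ \ v_0u)$. Then $\mathrm dv=(\det v_0)^{n-4}\mathrm dv_0\,\mathrm du$, and the quotient of $\mathrm dv_0$ by $\SO_4$ is a constant multiple of $d^{-1}\mathrm dg$. So we may normalise $\omega$ by
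\begin{equation}\label{eq:omega}
\omega=d^{\,n-5}\,\mathrm dg\wedge\mathrm du .
\end{equation}
Let $\mathcal R_\infty\subset\Wc(\R)$ be given by $|x|\le1$, and let $\mathcal R_p\subset\Wc(\Q_p)$ be the set where $x$ is primitive. Let $\nu_p$ be the measure $|\omega|_p$ on $\mathcal R_p$. After permuting the indices, any point of $\mathcal R_p$ of rank $4$ has $|g|_p,|u|_p\le1$. Hence $\nu_p$ is finite for all $p\le\infty$, and the points of rank less than $4$ modulo $p$ have measure $O(p^{5-n})$. The other points have measure $1+O(p^{-2})$, because $\#\Wc_4(\FF_p)=\#M^*(\FF_p)/\#\SO_4(\FF_p)$ for odd $p$ by Lang's theorem. Therefore
\begin{equation}\label{eq:nu}
\int\mathrm d\nu_p=1+O(p^{-2}),\qquad\int\chi_p\,\mathrm d\nu_p=1+O(p^{-2}),
\end{equation}
and $\nu=\prod_{p\le\infty}\nu_p$ is a finite measure on $\mathcal R=\Wc_4(\Adele)\cap\prod_{p\le\infty}\mathcal R_p$.

For $\ba\in\mathcal U(\Q_p)$, the Leray form $\omega/\bigwedge_j\mathrm d(a_j\cdot x)$ on the cone over $X_\ba$ is homogeneous of degree $2n-k=1$. Let $\sigma_{\ba,p}$ be its measure, restricted to $\mathcal R_p$. As usual (see \cite[\S5]{Peyre}), its image on $X_\ba(\Q_p)$ is $1-1/p$ times the local Tamagawa measure if $p$ is finite, and twice that measure if $p=\infty$. So for $\ba\in\mathcal U(\Q)$ the measure $\sigma_\ba=\prod_{p\le\infty}\sigma_{\ba,p}$ pushes forward to $2\tau$, and
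\begin{equation}\label{eq:tau}
4\int_{X_\ba(\Adele)^{\Br}}f\,\mathrm d\tau=\int f\,\mathrm d\sigma_\ba+\int f\chi\,\mathrm d\sigma_\ba .
\end{equation}
Note also that $\sigma_{\ba,\infty}=A^{-k}\sigma_{\ba/A,\infty}$.

\section{Quaternary quadratic forms}\label{s:quaternary}
Let $\mathcal S(B)$ be the set of $\bx\in\Wc_4(\Q)$ such that $x$ is a primitive integer vector with $|x|\le B$. It maps two-to-one onto the points of $W(\Q)$ of rank $4$ and height at most $B$.

\begin{definition}
A point $\bx\in\mathcal S(B)$ is \emph{$T$-reduced} if $\bx=\pi_{g,d}(v)$, where $g$ is integral with $|g|\le T$, the map $v\colon\Z^n\to\Z^4$ is surjective, and the singular values of $v$ lie in $[B^{1/2}/T,TB^{1/2}]$.
\end{definition}

\begin{lemma}\label{lem:tail}
We have $\#\mathcal S(B)\ll B^{2n}$. At most $\eta(T)B^{2n}$ points of $\mathcal S(B)$ are not $T$-reduced, where $\eta(T)\to0$ as $T\to\infty$. There are $o(B^{2n})$ points of $W(\Q)$ of rank at most $3$ and height at most $B$.
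\end{lemma}

\begin{proof}
Let $x$ have rank $4$, and let the rows of $v$ be a reduced basis of the primitive lattice in the image of $x$. Their lengths are $\asymp\lambda_i=2^{-u_i}B^{1/2}$ for integers $u_1\ge\dots\ge u_4$. Then $x=v^Tgv$ with $g$ integral, and $g_{ij}\ll2^{u_i+u_j}$ because a reduced basis is almost orthogonal. Since $\det g\ne0$, both $u_1+u_4$ and $u_2+u_3$ are bounded below.

There are $O(\prod\lambda_i^n)$ bases with lengths $O(\lambda_i)$, and each of our lattices has $\gg\prod_{j<i}\lambda_i/\lambda_j$ of them. So there are $O(\prod\lambda_i^{n+5-2i})$ lattices, and the number of points with a given $u$ is $O(B^{2n}2^{-\Xi(u)})$, where
\[
\Xi(u)=\sum_i(n+5-2i)u_i-\sum_{i\le j}\max(0,u_i+u_j).
\]
The cone $u_1\ge\dots\ge u_4$, $u_1+u_4\ge0$, $u_2+u_3\ge0$ is a union of Weyl chambers of type $C_4$, and $\Xi$ is linear on each. Their extreme rays are spanned by vectors with entries in $\{0,\pm1\}$ and $\sum u_i\ge0$. If $\sum u_i>0$ then $\Xi(u)>0$, as $n$ is large. The remaining rays are $(1,0,0,-1)$ and $(1,1,-1,-1)$, where $\Xi=2$. Thus $\Xi(u)\ge c|u|-O(1)$ for some $c>0$ and all $u$ that occur. Summing over $u$ gives the first two claims, since points with bounded $u$ are $T$-reduced for a bounded $T$.

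In rank at most $3$ the same parametrisation has $\prod\lambda_i\ll B^{3/2}$ and $|g|\ll B$, which gives $O(B^{3n/2+7})$ points.
\end{proof}

We shall use Ekedahl's sieve \cite{Ekedahl} in the following form. If $Z\subset\AAA^m_\Z$ is closed and $Z_\Q$ has codimension at least $2$, then the upper density of the integer vectors reducing into $Z$ modulo some prime $p>z$ tends to $0$ as $z\to\infty$.

\begin{prop}\label{prop:W}
Regard $\bx\in\mathcal S(B)$ as a point of $\mathcal R$, with real component $B^{-1}\bx$. For every bounded continuous function $F$ on $\mathcal R$,
\[
\lim_{B\to\infty}B^{-2n}\sum_{\bx\in\mathcal S(B)}F(\bx)=2\int_{\chi=1}F\,\mathrm d\nu=\int F\,\mathrm d\nu+\int F\chi\,\mathrm d\nu .
\]
\end{prop}

\begin{proof}
Let $g$ run over matrices of determinant $1$ representing the rational classes of quaternary forms of square determinant. Put $G_g=\SO(g)$ and $\pi_g=\pi_{g,1}$. Then $\Wc_4(\Q)=\bigsqcup_gG_g(\Q)\backslash M^*(\Q)$, and we set
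\[
\mathcal Y=\bigsqcup_gG_g(\Q)\backslash M^*(\Adele).
\]
The complement of $M^*$ in the space of matrices has codimension $n-3$. Counting lattice points and applying Ekedahl's sieve, we find that for $\Psi\in C_c(M^*(\Adele))$
\[
B^{-2n}\sum_{v\in M^*(\Q)}\Psi(B^{-1/2}v_\infty,v_{\mathrm{fin}})\longrightarrow\int\Psi\,\mathrm dv .
\]
The group $G_g(\Q)$ acts freely and properly discontinuously on $M^*(\Adele)$, so every compactly supported continuous function on the quotient is the sum of the translates of some $\Psi$. The rescaled counting measures therefore converge vaguely to $\mathrm dv$ on $\mathcal Y$.

The preimage of $\mathcal R$ in $\mathcal Y$ has boundary of measure zero. The $T$-reduced points lie in a compact subset of $\mathcal Y$ which is independent of $B$. By Lemma~\ref{lem:tail} no mass escapes, so the limit in the proposition is $\sum_g\int F(\pi_gv)\,\mathrm dv$, the integrals being over the preimage of $\mathcal R$ in $\mathcal Y$.

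The form $\mathrm dv$ is the product of $\pi_g^*\omega$ and a rational invariant form on $G_g$, and $G_g$ has Tamagawa number $2$ \cite{Weil}. Hence the term of index $g$ is $2\int F\,\mathrm d\nu$, taken over $\mathcal R\cap\pi_g(M^*(\Adele))$. By the Hasse--Minkowski classification of rational quadratic forms, these sets are disjoint and their union is $\{\chi=1\}$.
\end{proof}

\section{Local densities}\label{s:local}
\subsection{Singular members}
We identify a linear form $a$ with the symmetric matrix for which $a\cdot x=\tr(ax)$. Let $Z_r\subset\AAA^N$ be the locus of matrices of rank $r$. A form $a$ vanishes on the tangent space $T_xZ_r$ if and only if $ax=0$ as a matrix.

\begin{definition}
A tuple $\ba$, over a field of characteristic other than $2$, is \emph{mild} if $\Sigma(\ba)$ is finite and each of its points is of one of the following types.
\begin{enumerate}
\item[(a)] We have $\rk x\ge3$, and the differentials of the $a_j$ on $\Wc$ have rank $k-1$. The combination of the $a_j$ with vanishing differential has Hessian of rank at least $3$ on their common kernel.
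\item[(b)] We have $\rk x=2$, and the restrictions of the $a_j$ to $T_xZ_2$ have rank $k-1$. The combination vanishing on $T_xZ_2$ is a matrix of rank $n-2$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:mild}
The tuples which are not mild lie in a closed subset of $\AAA^{kN}_\Q$ of codimension at least $2$.
\end{lemma}

\begin{proof}
The tuples for which $X_\ba$ has a point of rank $1$ have codimension at least $k-(n-1)=n$. For $r=2,3,4$ let $C_r$ be the variety of triples $(\ba,[x],[\lambda])$ such that $x\in Z_r$, all $a_j\cdot x$ vanish, and $a_\lambda=\sum\lambda_ja_j$ vanishes on $T_xZ_r$. It is a vector bundle over $\PPP(Z_r)\times\PPP^{k-1}$ of rank $(k-1)(N-1)+N-\dim Z_r$. So it is irreducible of dimension $kN-1$.

Every point of $\Sigma(\ba)$ of rank $r$ comes from $C_r$. For $r=2$ this is because $\dim\PPP(Z_2)=k-1$. For $r=3,4$ it is because the differential of $v\mapsto v^Tv$ has image $T_xZ_r$. The tuples over which some $C_r$ has an infinite fibre have codimension at least $2$. Conditions (a) and (b) are open on $C_r$, so it remains to see that they can be satisfied.

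This is clear for (b). For (a), take $a_k\ne0$ with $a_kx=0$. Its Hessian on $\Wc$ pulls back to the quadratic form $\tr(a_kv^Tv)$, and so has rank at least $4$. Choose three tangent vectors spanning a non-degenerate subspace. Since $\dim Z_r\ge3n-3\ge k+3$, there are forms $a_1,\dots,a_{k-1}$ which are independent on $T_xZ_r$ and vanish on $x$ and on these three vectors.
\end{proof}

By spreading out, for large $p$ the tuples over $\FF_p$ which are not mild lie in the reduction of this closed subset. Also $\#\Sigma(\ba)=O(1)$ for mild $\ba$.

\subsection{Finite places}
\begin{lemma}\label{lem:sigma}
Let $p$ be large.
\begin{enumerate}
\item If $\ba\in\Z_p^{kN}\cap\mathcal U(\Q_p)$ is mild modulo $p$, then $\int\mathrm d\sigma_{\ba,p}$ and $\int\chi_p\,\mathrm d\sigma_{\ba,p}$ are both $1+O(p^{-3/2})$.
\item There are $\gg p^{kN-1}$ classes modulo $p$ such that, for every $\ba\in\mathcal U(\Q_p)$ in one of them, $\chi_p$ takes both values on $X_\ba(\Q_p)$.
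\end{enumerate}
\end{lemma}

\begin{proof}
Let $D=2n-6$. In (1), the scheme $X_\ba$ is proper over $\Z_p$ and smooth outside finitely many points. Its vanishing cycles are supported at these points, in degrees at most $D$ \cite[Exp.~I, \S4]{SGA7}. So the geometric special and generic fibres have the same cohomology in degrees at least $D+2$. Theorem~\ref{thm:OR} and Deligne's bound on weights \cite{Deligne} give $\#X_\ba(\FF_p)=p^D+p^{D-1}+O(p^{D-3/2})$, the Betti numbers being bounded in the family. Thus the points reducing outside $\Sigma(\ba)$ have mass $1+O(p^{-3/2})$, and $\chi_p=1$ on them. It remains to show that each point of $\Sigma(\ba)$ contributes $O(p^{-2})$. There are $p-1$ residue discs of the cone above it.

For type (a), solve $k-1$ of the equations by Hensel's lemma. This leaves one equation on $(p\Z_p)^{2n-4}$, whose Hessian in three of the variables is invertible modulo $p$. Fix the other $2n-7$ variables. By the Morse lemma the equation becomes $q(u_1,u_2,u_3)=t$ with $q$ unimodular, and this has Leray measure $O(1)$. The total is $O(p\cdot p^{7-2n})$.

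For type (b), make a change of basis so that on the residue disc
\[
x=\begin{pmatrix}x_1&x_1u\\ u^Tx_1&u^Tx_1u+z\end{pmatrix},\qquad x_1\in\GL_2(\Z_p),\quad u\equiv0,\quad z\equiv0\pmod p .
\]
Here $\det x_1$ is a constant unit $\Delta$ times the square of an analytic function. So $\Wc$ is locally the product of the $k$-dimensional disc of the $(x_1,u)$ with the cone
\[
C=\{(z,o'):\rk z\le2,\ \Delta\wedge^2z=o'\otimes o'\}.
\]
Geometrically $C$ is the cone over $\PPP^{n-3}\times\PPP^{n-3}$, through $z=s_1s_2^T+s_2s_1^T$. By \eqref{eq:omega} the measure is $|\mathrm dx_1\,\mathrm du|$ times a measure on $C$ which is homogeneous of degree $n-2$ and is given by a regular form on $C\setminus\{0\}$.

We may assume that $a_k\equiv0\oplus a'\pmod p$ with $a'$ invertible. Solve the other equations for $k-1$ of the coordinates $(x_1,u)$, and let $t\in p\Z_p$ parametrise the remaining one. The last equation becomes $F(t,z)=0$ with $F\in\Z_p[[t,z]]$, and for $m\ge1$
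\begin{equation}\label{eq:shell}
p^{-m}\big(F(t,p^mz')-F(t,0)\big)\equiv\tr(a'z')\pmod p
\end{equation}
as power series in $z'$. The function $\tr(a'z')=2s_1^Ta's_2$ has no critical point on $C\setminus\{0\}$. Hence the shell $z=p^mz'$, with $z'$ primitive, has mass $O(p^{-m(n-2)+m})$. Integrating over $t$ and summing over $m$ and the discs gives $O(p^{3-n})$. This proves (1).

For (2), suppose that $\ba$ is mild modulo $p$ and has an $\FF_p$-point of type (b) with $x_1$ anisotropic. The level sets of $\tr(a'z')$ on $C$ are geometrically irreducible, so by Lang--Weil each has an $\FF_p$-point of rank $2$. By \eqref{eq:shell} with $m=1$ and Hensel's lemma, $X_\ba(\Q_p)$ has a point whose quaternary form is $x_1\perp pz_1$ with $z_1$ unimodular. The determinant is a square, so $z_1$ is anisotropic too, and $\chi_p=-1$. The value $1$ is taken by (1).

There are $\gg p^{kN-1}$ points of $C_2(\FF_p)$ with $x$ anisotropic. Points of type (b) are isolated in the fibres of $C_2\to\AAA^{kN}$, so by Lemma~\ref{lem:mild} only $O(p^{kN-2})$ points lie over tuples which are not mild. Each mild tuple has $O(1)$ preimages, and (2) follows.
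\end{proof}

\subsection{The size of Peyre's constant}
For $p\le\infty$, the complement of $\mathcal U(\Q_p)$ is closed and has measure zero. So, after discarding an arbitrarily small proportion of the integral $\ba$ with $|\ba|\le A$, we may assume for any fixed $z$ that
\begin{equation}\label{eq:compact}
\ba/A\text{ and }\ba\text{ lie in fixed compact subsets of }\mathcal U(\R)\text{ and }\mathcal U(\Q_p)\text{ respectively, for all }p\le z .
\end{equation}
If $z$ is large, Ekedahl's sieve and Lemma~\ref{lem:mild} let us assume in the same way that
\begin{equation}\label{eq:mildall}
\ba\text{ is mild modulo every prime }p>z .
\end{equation}

\begin{prop}\label{prop:size}
We have $\#\mathcal F(A)\gg A^{kN}$ for large $A$. For each $\delta>0$ there is a $C$ such that, for large $A$, all but $\delta A^{kN}$ of the $\ba\in\mathcal F(A)$ satisfy $C^{-1}\le A^kc(X_\ba)\le C$.
\end{prop}

\begin{proof}
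The rational points of $\mathcal X$ are Zariski dense, so some integral $\ba_0\in\mathcal U(\Q)$ has $X_{\ba_0}(\Q)\ne\varnothing$. Fix a large $z$. Suppose that $\ba$ is close to $\ba_0$ at each $p\le z$, that $\ba/A$ is close to a fixed non-zero real multiple of $\ba_0$, and that \eqref{eq:mildall} holds. Then $X_\ba$ is everywhere locally soluble. By Ekedahl's sieve these $\ba$ have positive density.

For the second claim, note that $\sum1/p$ diverges. By Lemma~\ref{lem:sigma}(2) and the Chinese remainder theorem, we may choose $z$ so that for all but a small proportion of $\ba$ there is a prime $p_0\le z$ at which $\chi_{p_0}$ takes both values. Assume also \eqref{eq:compact} and \eqref{eq:mildall}. The family of manifolds $X_\ba(\Q_p)$ is locally trivial over $\mathcal U(\Q_p)$, and $\chi_p$ is locally constant. So on a compact set the masses $\sigma_{\ba,p}(\chi_p=\pm1)$ are bounded above, and bounded below when non-zero. If $X_\ba(\Adele)\ne\varnothing$, we can use $p_0$ to choose attained signs at $\infty$ and at the primes $p\le z$ with product $1$. Lemma~\ref{lem:sigma}(1) controls the primes $p>z$, and both bounds follow.
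\end{proof}

\section{The variance}\label{s:variance}
Fix $T\ge1$, on which implied constants in this section may depend, and let $A$ be large. Put
\[
P=TB^{1/2},\qquad U=AP^2,\qquad\rho=\frac1{1000\theta}.
\]
By \eqref{eq:range} we have
\begin{equation}\label{eq:AP}
P^{1/(\theta n)}\le A\le P^{2/n}.
\end{equation}
Fix non-singular integral symmetric $4\times4$ matrices $g,g'$ with $|g|,|g'|\le T$. Let $v,w$ be independent and uniformly distributed among the integral $4\times n$ matrices with entries in $[-P,P]$, and put
\[
x=v^Tgv,\qquad y=w^Tg'w .
\]
The symbol $\Pr$ refers to this distribution.

We use two standard majorants, built from the Fej\'er kernel. For $R,C\ge1$ there is a trigonometric polynomial $\Phi_R\ge0$ of degree at most $R$, with coefficients $O_C(1/R)$, such that $\Phi_R(\gamma)\ge1$ for $\|\gamma\|\le C/R$. There is also a function $\varpi_R\ge0$ on $\Z$, at least $1$ on $[-R,R]$, such that $\sum_u\varpi_R(u)e(u\gamma)$ is $O(R)$ and vanishes unless $\|\gamma\|\le1/R$.

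\subsection{Small fractional parts}
For $\gamma\in\TT$ and $L\ge1$ define
\[
h_L(\gamma)=\min_{q\ge1}\max\big(q,\,LP^2\|q\gamma\|\big),\qquad h=h_1 .
\]
Moving $\gamma$ by $O(1/(LP^2))$ changes $h_L(\gamma)$ by a bounded factor, and $h(\gamma)\le P$ by Dirichlet's theorem. The lattice $\{(m/P,P(m\gamma-m')):m,m'\in\Z\}$ has covolume $1$ and first minimum $h(\gamma)/P$. Hence, for any $\zeta\in\TT$ and fixed $C\ge1$,
\begin{equation}\label{eq:count}
\#\{|m|\le CP:\|m\gamma-\zeta\|\le1/P\}\ll P/h(\gamma),
\end{equation}
and the reverse inequality holds when $\zeta=0$.

The next lemma uses a maximal dissociated set, a device familiar from inverse Littlewood--Offord theory \cite{TV}.

\begin{lemma}\label{lem:clique}
Let $L\ge1$, $1\le s\le n$ and $\boldsymbol\alpha,\boldsymbol\beta\in\TT^r$. Suppose that $h(c\cdot\boldsymbol\alpha)h(c\cdot\boldsymbol\beta)\ge D$ for all non-zero $c\in\Z^r$ with $|c|\le L$. Then
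\[
\Pr\big(\|\alpha_lx+\beta_ly\|\le C/L\text{ for all }l\le r\big)\ll_{r,C}\big(L^{-rs}+L^{rs}D^{-4}\big)^{n-s}.
\]
\end{lemma}

\begin{proof}
Let $z_i=(v_i,w_i)\in\Z^8$ be formed from the $i$-th columns, and put $\zeta_{l,i}=(\alpha_lgv_i,\beta_lg'w_i)\in\TT^8$. Then $\alpha_lx_{ij}+\beta_ly_{ij}=z_j\cdot\zeta_{l,i}$. Call a set $I$ of indices \emph{dissociated} if
\[
\Big\|\sum_{i\in I}\sum_{l\le r}c_{l,i}\zeta_{l,i}\Big\|>1/P
\]
for every non-zero integer array with $|c_{l,i}|\le L$. There is either a dissociated set of size $s$, or a maximal one of smaller size. There are $O(1)$ possibilities for this set $I$. Fix it and condition on the $z_i$ with $i\in I$; the other $z_j$ remain independent.

In the first case, each $j\notin I$ must satisfy $\|z_j\cdot\zeta_{l,i}\|\le C/L$ for all $l$ and all $i\in I$. Majorise these $rs$ conditions by $\Phi_L$, and the range of each coordinate of $z_j$ by $\varpi_P$. Only the zero frequency survives, so the probability is $O(L^{-rs})$.

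In the second case, $I\cup\{j\}$ is not dissociated. So for one of $O(L^{rs})$ arrays, whose $j$-th column $c$ is non-zero, the point $((c\cdot\boldsymbol\alpha)gv_j,(c\cdot\boldsymbol\beta)g'w_j)$ lies in a given ball of radius $1/P$. Apply \eqref{eq:count} to the eight coordinates of $(gv_j,g'w_j)$. The total probability is $O(L^{rs}D^{-4})$.

In both cases we multiply over $n-s$ indices $j\notin I$.
\end{proof}

\begin{lemma}\label{lem:single}
Let $L\in\{A^{1/2},A\}$ and $1\le E\le P^\rho$. The probability that there exist $\alpha,\beta\in\TT$ with
\[
\|\alpha x+\beta y\|\le2/L\qquad\text{and}\qquad h_L(\alpha)h_L(\beta)\ge E
\]
is $O(E^{-9n/5})$.
\end{lemma}

\begin{proof}
Round $\alpha$ and $\beta$ to multiples of $1/\lceil LP^2\rceil$. Then $\|\alpha x+\beta y\|\ll1/L$ and $D\coloneqq h_L(\alpha)h_L(\beta)\gg E$. There are $O(P^5)$ rounded pairs, and $O(D_1^4)$ of them have $D\le D_1$. Put $D_0=\min(D,P^\rho)$. As $n$ is large, it suffices to bound the probability for a fixed pair by $O(D_0^{-1.9n})$.

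We claim that there are a real number $1\le L_0\le D_0^{1/200}$ and an integer $1\le t\le L/L_0$ such that
\begin{equation}\label{eq:claim}
h(ct\gamma)\ge h_L(\gamma)/(2L_0)\qquad\text{for }\gamma\in\{\alpha,\beta\}\text{ and integers }1\le c\le L_0 .
\end{equation}
If $D_0\ge L^{200}$, take $L_0=L$ and $t=1$. Then \eqref{eq:claim} is immediate from the definitions.

Otherwise $D=D_0<L^{200}$, by \eqref{eq:AP}. Take $L_0=D^{1/400}\le L^{1/2}$. For $\gamma\in\{\alpha,\beta\}$ let $b/q$ be a reduced fraction attaining the minimum in $h_L(\gamma)$. The two denominators are at most $L^{200}$, so some prime $t\in[L/(2L_0),L/L_0]$ divides neither. Let $h'=h(ct\gamma)$ be attained at $q'$, and put $q''=q'ct$. We may assume $h'\le D$. Then $q\|q''\gamma\|+q''\|q\gamma\|\le2D^2/P^2<1$, so the approximation to $\gamma$ with denominator $q''$ equals $b/q$. It follows that $q\mid q'c$, whence $q\le L_0h'$. It also follows that $\|q''\gamma\|\ge t\|q\gamma\|$, whence $LP^2\|q\gamma\|\le Lh'/t\le2L_0h'$. This proves \eqref{eq:claim}.

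Now $\|t\alpha x+t\beta y\|\ll1/L_0$. We may assume $D_0>1$. Apply Lemma~\ref{lem:clique} to $(t\alpha,t\beta)$, with $r=1$, with $L_0$ in place of $L$, and with $s$ the least integer such that $L_0^s\ge D_0^2$. In the first case $s\le1+4\rho\theta n$ by \eqref{eq:AP}, and in the second $s=800$. So $s\le n/100$, and the probability is
\[
\ll\big(L_0^9D_0^{-2}\big)^{n-s}\ll D_0^{-1.9n}.\qedhere
\]
\end{proof}

\subsection{Generic points}
Put $\ell_0=P^{4/(n-4)-1/n^2}$.

\begin{definition}
A point $\bx\in\mathcal S(B)$ is \emph{generic} if it is $T$-reduced and satisfies the following.
\begin{enumerate}
\item[(G1)] The kernel of $x$ has no non-zero integer vector $\ell$ with $|\ell|<\ell_0$.
\item[(G2)] Whenever $\|\alpha x\|\le A^{-1/2}$, we have $\|\alpha x\|=\|\alpha\|\,|x|$.
\end{enumerate}
Let $\mathcal G_T$ be the set of generic points.
\end{definition}

This set is stable under $x\mapsto-x$. Note that $T$-reduced points have $|x|\asymp P^2$.

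\begin{lemma}\label{lem:generic}
All but $o(B^{2n})$ of the $T$-reduced points are generic. For $\bx\in\mathcal G_T$ and $R\ge A^{1/2}$ we have
\begin{equation}\label{eq:one}
\#\{a\in\Z^N:|a|\le R,\ a\cdot x=0\}\ll R^{N-1}P^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
There are $O(1)$ choices of $(g,d)$, so we may estimate probabilities over $v$. For primitive $\ell$ with $|\ell|<\ell_0$ we have $\Pr(v\ell=0)\ll(P|\ell|)^{-4}$. So (G1) fails with probability $O(\ell_0^{n-4}P^{-4})=o(1)$.

For (G2), apply Lemma~\ref{lem:single} with $L=A^{1/2}$, $E=L^{1/3}$ and $\beta=0$. Outside an event of probability $o(1)$, every $\alpha$ with $\|\alpha x\|\le1/L$ has the form $b/q+\gamma$, where $b/q$ is reduced, $q\le L^{1/3}$ and $|\gamma x|\ll L^{-2/3}$. Then $\|bx/q\|<1/q$. As $x$ is primitive, this forces $q=1$, and (G2) follows.

Finally, majorise the range of each coordinate of $a$ by $\varpi_R$. This bounds the count in \eqref{eq:one} by $O(R^N\meas\{\alpha:\|\alpha x\|\le1/R\})$, and by (G2) the measure is at most $2/(R|x|)$.
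\end{proof}

\subsection{Pairs of points}
For $\bx,\by\in\mathcal G_T$ define
\begin{gather*}
\Gamma(x,y)=\{(\alpha,\beta)\in\TT^2:\|\alpha x+\beta y\|\le1/A\},\qquad K(x,y)=U^2\meas\Gamma(x,y),\\
J(x,y)=\max\{h_A(\alpha)h_A(\beta):\|\alpha x+\beta y\|\le2/A\}.
\end{gather*}
The quantity $K$ measures the failure of independence mentioned in the introduction. By (G2), each horizontal or vertical slice of $\Gamma$ has measure $O(1/U)$. So if $\mu$ is either marginal of the uniform probability measure on $\Gamma$, then $\mu$ has density $O(U/K)$. By Parseval's identity,
\begin{equation}\label{eq:parseval}
\sum_{m\in\Z}|\widehat\mu(m)|^2\ll U/K .
\end{equation}
We call the difference of two independent uniform points of $\Gamma$ a \emph{random difference}. It satisfies $\|\alpha x+\beta y\|\le2/A$, and its marginals have Fourier coefficients $|\widehat\mu(m)|^2$.

The next three lemmas treat small, intermediate and very large values of $K$.

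\begin{lemma}\label{lem:small}
If $\bx,\by\in\mathcal G_T$ and $J(x,y)\le P^\rho$, then $K(x,y)\ll J(x,y)^{4/5}$.
\end{lemma}

\begin{proof}
Put $I=J^{1/2}$. A random difference always has a coordinate $\gamma$ with $h_A(\gamma)\le I$. So one of the two coordinates has this property with probability at least $1/2$. The indicator function of the property is at most $\sum_{q\le I}\Phi_{U/I}(q\gamma)$. Let $\tau_I(m)$ be the number of positive integers $q\le I$ dividing $m$. Taking expectations gives
\[
1\ll\frac IU\sum_{|m|\le U}\tau_I(m)|\widehat\mu(m)|^2 .
\]
Since $I^3\le U$, we have $\sum_{|m|\le U}\tau_I(m)^3\ll U(\log2I)^8$. H\"older's inequality, the bound $|\widehat\mu|\le1$ and \eqref{eq:parseval} now give $1\ll I(\log2I)^{8/3}K^{-2/3}$. Hence $K\ll I^{3/2}(\log2I)^4\ll J^{4/5}$.
\end{proof}

\begin{lemma}\label{lem:middle}
For $K_1\ge1$, the number of pairs $\bx,\by\in\mathcal G_T$ with $K(x,y)\ge K_1$ is
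\[
O\big(P^{8n+\rho n/2}\min(K_1,P)^{-4n}\big).
\]
\end{lemma}

\begin{proof}
Put $K_0=\min(K_1,P)$ and $r=\lceil40\theta/\rho\rceil$, which is independent of $n$. For such a pair, take $r$ independent random differences $(\alpha_l,\beta_l)$. Let $c\in\Z^r$ have $c_l\ne0$. By \eqref{eq:AP} the divisor function is $O(A)$ on $[1,P^2]$. So the reverse of \eqref{eq:count}, together with \eqref{eq:parseval}, gives
\[
\mathbb E\,\frac{P}{h(c\cdot\boldsymbol\beta)}\ll\sum_{|m|\le P}\mathbb E\,\Phi_P(m\,c\cdot\boldsymbol\beta)\ll\frac1P\sum_{|m|,|m'|\le P}|\widehat\mu(c_lmm')|^2\ll1+\frac{AU}{PK_1}\ll\frac{A^2P}{K_0}.
\]
The same holds for $\boldsymbol\alpha$. Summing over the $O(A^r)$ non-zero $c$ with $|c|\le A$, we find a choice of $(\boldsymbol\alpha,\boldsymbol\beta)$ for which
\[
h(c\cdot\boldsymbol\alpha),\ h(c\cdot\boldsymbol\beta)\gg K_0/A^{r+2}\ \text{ for all such }c,\qquad\|\alpha_lx+\beta_ly\|\ll1/A\ \text{ for all }l .
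\]
These properties survive rounding to multiples of $1/\lceil U\rceil$, which leaves $O(U^{2r})$ possibilities for $(\boldsymbol\alpha,\boldsymbol\beta)$.

Fix one of them. Apply Lemma~\ref{lem:clique} with $L=A$ and with $s$ the least positive integer such that $A^{rs}\ge K_0^4$. By \eqref{eq:AP} we have $s\le1+4\theta n/r\le1+\rho n/10$ and $A^n\le P^2$. The number of pairs is therefore
\[
\ll P^{8n}U^{2r}\big(A^{9r+16}K_0^{-4}\big)^{n-s}\ll P^{8n+24r+36+2\rho n/5}K_0^{-4n}.
\]
This suffices, as $n$ is large in terms of $\theta$.
\end{proof}

The diagonal shows that Lemma~\ref{lem:middle} cannot be much improved when $K_1$ is close to $P^2$. We show instead that this range contains only trivial pairs.

\begin{lemma}\label{lem:top}
If $\bx,\by\in\mathcal G_T$ and $\ker x\ne\ker y$, then $K(x,y)\ll A^2P^{2-1/(26\theta)}$.
\end{lemma}

\begin{proof}
Let $\Lambda=\{a\in\Z^N:a\cdot x=a\cdot y=0\}$, with successive minima $\lambda_i$, and put
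\[
\mathcal N(R)=R^{-N}\#\{a\in\Lambda:|a|\le R\}\asymp R^{-N}\prod_i\max(1,R/\lambda_i).
\]
The logarithm of the right-hand side is a convex function of $\log R$. Majorising each of the $N$ conditions defining $\Gamma$ by $\Phi_A$ gives $\meas\Gamma\ll\mathcal N(A)$. By \eqref{eq:one} we have $\mathcal N(A^{1/2})\ll P^{-2}$. We claim that $\mathcal N(A^{13\theta})\ll P^{-3}$. Convexity then gives $\mathcal N(A)\ll P^{-2-1/(26\theta-1)}$, and the lemma follows.

Write $x=v^Tgv$ and $y=w^Tg'w$ as in the definition of $T$-reduced, and put $R_0=P^{6/n}$. The lattice $\Z^n\cap\ker v$ has rank $n-4$ and determinant $O(P^4)$. By (G1) its last minimum is $O(P^4/\ell_0^{n-5})$, which is less than $R_0$. So there is an integer vector $\ell$ with $|\ell|\le R_0$, $v\ell=0$ and $w\ell\ne0$.

By (G1) for $y$, the kernel of $w$ has $O((R_0/\ell_0)^{n-4})$ integer vectors of norm at most $2R_0$. As $\ell'$ runs over the integer vectors with $|\ell'|\le R_0$, the vector $w\ell'$ therefore takes $\gg R_0^4P^{4-1/n}$ values. These lie in a box of side $O(R_0P)$ in $\Z^4$, and such a box has $O((R_0P)^3)$ integer points on any hyperplane. Hence $\ell^Ty\ell'=(g'w\ell)\cdot(w\ell')$ takes $\gg P$ values.

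The linear forms $z\mapsto\ell^Tz\ell'$ vanish at $x$, and have integer coefficients of size at most $2R_0^2\le A^{13\theta}$. We have just seen that they lie in $\gg P$ different cosets of $\Lambda$. Translating the short vectors of $\Lambda$ by these forms and applying \eqref{eq:one} with $R=2A^{13\theta}$, we get $P\mathcal N(A^{13\theta})\ll P^{-2}$.
\end{proof}

\subsection{The mean square estimate}
Fix a smooth even function $\psi_0\colon\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and let $\phi$ be its Fourier transform. Thus $\int\phi=1$. Given a positive integer $Q$ and $Y\ge1$, define for $\alpha\in\TT$ and $t\in\Z$
\[
\psi(\alpha)=\sum_{b\in\Z}\psi_0\Big(\frac{AB}Y\Big(\alpha-\frac bQ\Big)\Big),\qquad\kappa(t)=\int_\TT\psi(\alpha)e(\alpha t)\,\mathrm d\alpha=\mathbf 1_{Q\mid t}\,\frac{QY}{AB}\,\phi\Big(\frac{Yt}{AB}\Big).
\]
For a set $\mathcal Z\subseteq\mathcal S(B)$ and a function $f$ on it with $|f|\le1$, put
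\[
S(\ba;\mathcal Z)=\sum_{\bx\in\mathcal Z}f(\bx)\prod_{j=1}^k\mathbf 1_{a_j\cdot x=0},\qquad S^{\mathrm{loc}}(\ba;\mathcal Z)=\sum_{\bx\in\mathcal Z}f(\bx)\prod_{j=1}^k\kappa(a_j\cdot x).
\]

\begin{prop}\label{prop:variance}
Let $M\ge1$ be an integer, let $M!$ divide $Q$, and let $Y\ge M$. If $A$ is large in terms of $T,Q,Y$, then
\[
A^{-kN}\sum_{|\ba|\le A}\big|S(\ba;\mathcal G_T)-S^{\mathrm{loc}}(\ba;\mathcal G_T)\big|^2\ll\frac1M\Big(\frac B{A^k}\Big)^2+\frac B{A^k},
\]
with an implied constant independent of $M$, $Q$ and $Y$.
\end{prop}

\begin{proof}
For large $A$ we have $0\le\psi\le1$. The difference equals
\[
\sum_{\bx\in\mathcal G_T}f(\bx)\int_{\TT^k}\Big(1-\prod_j\psi(\alpha_j)\Big)e\Big(\sum_j\alpha_j\,a_j\cdot x\Big)\mathrm d\boldsymbol\alpha .
\]
Majorise the range of each coordinate of $\ba$ by $\varpi_A$, and open the square, with variables $\bx,\boldsymbol\alpha$ and $\by,\boldsymbol\beta$. The sum over $\ba$ is $O(A^{kN})$, and it vanishes unless $(\alpha_j,-\beta_j)\in\Gamma(x,y)$ for every $j$. If $J(x,y)\le M$, this forces $h_A(\alpha_j)\le M$ and hence $\psi(\alpha_j)=1$ for every $j$, so the pair contributes nothing. The mean square is therefore
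\[
\ll U^{-2k}\sum_{\substack{\bx,\by\in\mathcal G_T\\ J(x,y)>M}}K(x,y)^k .
\]

If $\ker x=\ker y$, then $w=\gamma v$ for an integral $4\times4$ matrix $\gamma$ with bounded entries. There are $O(P^{4n})$ such pairs, and $K\ll U$ always holds. They contribute $O(P^{4n}U^{-k})=O(B/A^k)$.

Since $P^{8n}U^{-2k}\asymp(B/A^k)^2$, it remains to show that the sum of $K^k$ over the other pairs is $O(P^{8n}/M)$. We use $k<2n$ and decompose dyadically.
\begin{itemize}
\item Pairs with $E<J\le2E$, where $M\le E$ and $J\le P^\rho$, contribute $O(P^{8n}E^{8n/5-9n/5})$ by Lemmas~\ref{lem:single} and~\ref{lem:small}. The sum over $E$ is $O(P^{8n}/M)$.
\item Pairs with $J>P^\rho$ and $K\le P^{\rho/2}$ contribute $O(P^{8n+\rho n-9\rho n/5})$ by Lemma~\ref{lem:single}.
\item Pairs with $K\asymp K_1$, where $P^{\rho/2}\le K_1\le P$, contribute $O(P^{8n+\rho n/2}K_1^{-2n})$ by Lemma~\ref{lem:middle}. The sum over $K_1$ is $O(P^{8n-\rho n/2})$.
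\item There are $O(P^{4n+\rho n/2})$ pairs with $K>P$, by Lemma~\ref{lem:middle}. By Lemma~\ref{lem:top} and \eqref{eq:AP}, each has $K^k\ll P^{8+4n-n/(13\theta)}$. They contribute $O(P^{8n-\rho n/2})$.
\end{itemize}
This proves the proposition.
\end{proof}

\section{Conclusion}\label{s:end}
\subsection{Thin sets}
\begin{lemma}\label{lem:thin}
Let $\Omega\subset\mathcal X(\Q)$ be thin and fix $T$. The number of pairs $(\ba,\bx)$ with $|\ba|\le A$ and $\bx\in\mathcal G_T$ which define a point of $\Omega$ is $o(A^{kN}B/A^k)$.
\end{lemma}

\begin{proof}
Fix $(g,d)$, and let $\mathcal X'$ be the variety of pairs $(\ba,v)$ with $v\in M^*$ and $a_j\cdot v^Tgv=0$ for all $j$. It has dimension $D=4n+k(N-1)$. The generic fibre of $\mathcal X'\to\mathcal X$ is a torsor under the connected group of proper similitudes of $g$, so the preimage $\Omega'$ of $\Omega$ is thin. We may assume that $\Omega'$ is of type I or of type II. There are then $\vartheta<1$ and infinitely many primes $p$ modulo which the integral points of $\Omega'$ occupy at most $\vartheta p^D$ classes \cite[\S3.6]{Serre}.

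Let $q$ be a product of $m$ such primes, so that at most $\vartheta^mq^D$ classes modulo $q$ are occupied. In each class there are $O((P/q)^{4n})$ matrices $v$. If $v$ gives a generic point, then \eqref{eq:one} with $R=2A/q$ leaves $O((A/q)^{N-1}P^{-2})$ choices for each $a_j$ in its class, once $A$ is large. The total is $O_T(\vartheta^mA^{kN}B/A^k)$, and $m$ is arbitrary.
\end{proof}

\subsection{The main term}
Call a function on $W(\Adele)$ \emph{elementary} if it has the form $f=\prod_{p\le\infty}f_p$, with $f_p\colon W(\Q_p)\to[0,1]$ continuous and $f_p=1$ for almost all $p$. For $\ba\in\mathcal U(\Q)$ put
\[
\mathcal M(\ba)=4B\int_{X_\ba(\Adele)^{\Br}}f\,\mathrm d\tau .
\]

\begin{lemma}\label{lem:major}
Let $f$ be elementary, $M\ge1$ and $\delta>0$. There exist a multiple $Q$ of $M!$ and $Y\ge M$ such that, for large $A$,
\[
|S^{\mathrm{loc}}(\ba;\mathcal S(B))-\mathcal M(\ba)|\le\delta B/A^k
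\]
for all but $\delta A^{kN}$ of the $\ba$ with $|\ba|\le A$.
\end{lemma}

\begin{proof}
We take $Q=\prod_{p\le z}p^m$, where $z\ge M$ is so large that $f_p=1$ for $p>z$. For fixed $Q$ and $Y$, the functions
\[
F_\ba=f\prod_jQY\,\mathbf 1_{Q\mid a_j\cdot x}\,\phi(Ya_j\cdot x_\infty/A),\qquad|\ba|\le A,
\]
form a relatively compact family of bounded continuous functions on $\mathcal R$. So Proposition~\ref{prop:W} applies uniformly and gives
\[
S^{\mathrm{loc}}(\ba;\mathcal S(B))=\frac B{A^k}\Big(\prod_{p\le\infty}I_p^{(0)}+\prod_{p\le\infty}I_p^{(1)}+o(1)\Big).
\]
Here $I_p^{(i)}=1+O(p^{-2})$ for finite $p>z$ by \eqref{eq:nu}, while
\[
I_p^{(i)}=p^{mk}\int_{\text{all }a_j\cdot x\equiv0\ (p^m)}f_p\chi_p^i\,\mathrm d\nu_p\quad(p\le z),\qquad I_\infty^{(i)}=Y^k\int f_\infty\chi_\infty^i\prod_j\phi\Big(\frac{Ya_j\cdot x}A\Big)\mathrm d\nu_\infty .
\]

Under \eqref{eq:compact}, the forms $a_j\cdot x$ define a submersion near the cone over $X_\ba$, away from its vertex. Hence $I_p^{(i)}\to\int f_p\chi_p^i\,\mathrm d\sigma_{\ba,p}$ uniformly as $m\to\infty$. Likewise $I_\infty^{(i)}\to\int f_\infty\chi_\infty^i\,\mathrm d\sigma_{\ba/A,\infty}$ uniformly as $Y\to\infty$. The vertex causes no trouble: since $2n-1=k$, polar coordinates give $I_\infty^{(i)}=\int_0^1\mathcal J(tY)\,\mathrm dt$, where $\mathcal J(Y)$ is the corresponding integral over $|x|=1$, and $\mathcal J$ is bounded and convergent.

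We choose the parameters in the following order. First impose \eqref{eq:compact} and \eqref{eq:mildall} for some $z_1$, discarding at most $\delta A^{kN}/2$ tuples. By Lemma~\ref{lem:sigma}(1), all partial products of the local masses are then bounded. Next choose $z\ge z_1$ so large that the primes above $z$ affect both the products above and $A^k$ times the right-hand side of \eqref{eq:tau} by at most $\delta/4$. Impose \eqref{eq:compact} for this $z$, discarding at most $\delta A^{kN}/2$ further tuples. Finally take $m$ and $Y$ large. The lemma follows from \eqref{eq:tau}.
\end{proof}

\begin{lemma}\label{lem:rest}
If $A$ is large in terms of $T,Q,Y$, then
\[
A^{-kN}\sum_{|\ba|\le A}|S^{\mathrm{loc}}(\ba;\mathcal S(B)\setminus\mathcal G_T)|\ll\eta_1(T)^{1/2n}\frac B{A^k},
\]
where $\eta_1(T)=\eta(T)+1/T$ and the implied constant is independent of $T,Q,Y$.
\end{lemma}

\begin{proof}
Let $\bx\in\mathcal S(B)$. Since $x$ is primitive, there are $Q^{N-1}$ classes $a\bmod Q$ with $Q\mid a\cdot x$. In each class, sum first over the coordinate of $a$ which multiplies a largest entry of $x$. Then $a\cdot x$ runs through a progression of difference $Q|x|\le AB/Y$, on which $\sum|\kappa|\ll1/|x|$. Hence $\sum_{|a|\le A}|\kappa(a\cdot x)|\ll A^{N-1}/|x|$, and the mean in the lemma is $O(A^{-k}\sum_{\bx\notin\mathcal G_T}|x|^{-k})$.

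By Lemmas~\ref{lem:tail} and~\ref{lem:generic} this sum has at most $\eta_1B^{2n}$ terms, and $O(t^{2n})$ of them have $|x|\le t$. Splitting at $|x|=\eta_1^{1/2n}B$ gives the result.
\end{proof}

\subsection{Proofs of the main results}
Let $f$ be elementary and $\delta>0$. We claim that for every sufficiently large fixed $T$, and all $A$ large in terms of $T$,
\begin{equation}\label{eq:final}
|S(\ba;\mathcal G_T)-\mathcal M(\ba)|\le3\delta B/A^k\quad\text{for all but }3\delta A^{kN}\text{ of the }\ba\text{ with }|\ba|\le A .
\end{equation}
Take $T$ so large that the bound in Lemma~\ref{lem:rest} is at most $\delta^2B/A^k$. Next take $M$ so large that the bound in Proposition~\ref{prop:variance} is at most $\delta^3(B/A^k)^2$ for large $A$; this is possible because $B/A^k\to\infty$. Then take $Q$ and $Y$ from Lemma~\ref{lem:major}. The inequalities of Markov and Chebyshev give \eqref{eq:final}.

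The set $\mathcal G_T$ maps two-to-one onto its image in $W(\Q)$. So \eqref{eq:final} compares the sum of $f$ over the generic points of $X_\ba(\Q)$ with
\[
\tfrac12\mathcal M(\ba)=2B\int_{X_\ba(\Adele)^{\Br}}f\,\mathrm d\tau .
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $f=1$, so that $\frac12\mathcal M(\ba)=2c(X_\ba)B$. By Lemma~\ref{lem:thin} and Markov's inequality, almost all $X_\ba$ have at most $\delta B/A^k$ generic points in $\Omega$. Thus, for large $A$ and with at most $4\delta A^{kN}$ exceptions, the count in the theorem is at least $2c(X_\ba)B-3\delta B/A^k$. Given $\delta'>0$, Proposition~\ref{prop:size} gives $C$ with $c(X_\ba)\ge C^{-1}A^{-k}$ outside $\delta'A^{kN}$ further exceptions. Choose $\delta\le\min(\delta',\epsilon/3C)$. Since $\delta'$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
By the Stone--Weierstrass theorem there are elementary functions $f_1=1,f_2,\dots$ spanning a dense subspace of the continuous functions on $W(\Adele)$. For each $j$ choose $T_j\ge j$ and $A_j>A_{j-1}+1$ such that the following holds for $A\ge A_j$: the estimate \eqref{eq:final} is valid for $f_1,\dots,f_j$ with $\delta=1/j$ and $T=T_j$, and $\#(\mathcal S(B)\setminus\mathcal G_{T_j})\le\eta_1(T_j)B^{2n}$. For $A_j\le A<A_{j+1}$, let $\mathcal E_A$ consist of the points of height at most $B$ outside the image of $\mathcal G_{T_j}$.

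By Lemma~\ref{lem:tail} we have $\#\mathcal E_A=o(B^{2n})$, whereas $W(\Q)$ has $\gg B^{2n}$ points of height at most $B$ by Proposition~\ref{prop:W}. The required estimate for each $f_j$ follows from \eqref{eq:final} and Proposition~\ref{prop:size}, since $\#(\Br X_\ba/\Br\Q)=2$. The general case follows by uniform approximation, using the case $f=1$ to bound the error.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hasse}]
Apply Theorem~\ref{thm:main} with $\theta=2$ and $B=A^k\min(\xi(A),A)$. By Proposition~\ref{prop:size}, $c(X_\ba)>0$ for almost all $\ba\in\mathcal F(A)$.
\end{proof}

\end{document}
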